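\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\B}{\mathbb B}
\newcommand{\HN}{\mathcal H^{n-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\title[A characterization of the local boundedness of minimizers]{A necessary and sufficient condition for the local boundedness of minimizers under unbalanced anisotropic growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Scalar integral functionals are considered whose integrand is convex in the gradient and lies between two convex functions $\Phi\le\Psi$ of the full gradient. Neither bound has to be radial, orthotropic or of power type. For superlinear $\Phi$ and doubling $\Psi$, the pairs for which all local minimizers are locally bounded are characterized. The criterion compares the central sections of $\{\Phi\le\lambda\}$ with the widths of $\{\Psi\le\lambda\}$. When it holds, quasi-minimizers are locally bounded as well. Whenever it fails, an autonomous functional in the class has an unbounded minimizer.
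\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an open set in $\rn$, $n\ge2$. This paper deals with scalar functionals
\begin{equation}\label{F}
\mathcal F(u,\Omega)=\int_\Omega f(x,u,\nabla u)\,dx
\end{equation}
and with the following question. Suppose that $f$ is convex in the gradient variable $\xi$, and that its size is only known through a lower bound $\Phi(\xi)$ and an upper bound $\Psi(\xi)$. For which pairs $\Phi,\Psi$ must local minimizers be locally bounded?

If both bounds are multiples of one power of $|\xi|$, boundedness follows by De Giorgi's method \cite{LaUr,Giu}. In 1987 Giaquinta \cite{Gia} and Marcellini \cite{Ma1} found autonomous convex functionals, growing at different rates in different directions, with minimizers that blow up along a line; see also \cite{Ho,Ma2}. Sufficient conditions for boundedness have since been sought along two routes.

The first allows for anisotropy. For integrands comparable to $\sum_i|\xi_i|^{p_i}$, it suffices that no $p_i$ exceed the Sobolev conjugate of the harmonic mean of the exponents; see Fusco and Sbordone \cite{FuSb}, and \cite{BMS} for global bounds. Cianchi \cite{Ci2} treated integrands controlled on both sides by one fully anisotropic Young function. Cupini, Marcellini and Mascolo \cite{CMM} admitted an upper bound $|\xi|^q$, with $q$ up to the same Sobolev exponent. All these results rest on Sobolev inequalities in dimension $n$.

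The second route concerns radial bounds that differ from each other; early contributions include \cite{MoNa,DMP}. Building on an idea of Bella and Sch\"affner \cite{BeSch}, Hirsch and Sch\"affner \cite{HiSch} used Sobolev inequalities on spheres to reach the range $\frac1p-\frac1q\le\frac1{n-1}$ for $p,q$-growth, which is optimal by the examples above. Cianchi and Sch\"affner \cite{CiSch} extended this to radial bounds $A(|\xi|)$ and $B(|\xi|)$ of Orlicz type, with $B$ doubling and dominated by the $(n-1)$-dimensional Sobolev conjugate of $A$. The optimality of their condition is shown there for powers, through the same examples. Recent work in neighbouring directions includes \cite{MNP} on systems and \cite{AAKT} on linear equations with degenerate coefficients.

Here we answer the question for every superlinear $\Phi$ and every doubling $\Psi$, by means of one geometric condition which is both necessary and sufficient. The two routes are thereby merged, and each is supplied with a converse. In particular, the condition of \cite{CiSch} is necessary for each individual pair $A,B$ with $A$ superlinear. We also obtain the list of all doubling superlinear even convex integrands $F(\nabla u)$ whose minimizers are locally bounded. For anisotropic bounds that differ from each other, the admissible range is larger than that of \cite{CMM} and \cite{HiSch} already in the case of powers.

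\section{Main result}\label{sec:main}

By an \emph{$n$-dimensional Young function} we mean an even convex function $\Phi:\rn\to[0,\infty)$ such that $\Phi(0)=0$ and $\Phi(\xi)\to\infty$ as $|\xi|\to\infty$. It is \emph{superlinear} if $\Phi(\xi)/|\xi|\to\infty$. We write $\Phi\in\Delta_2$ near infinity if $\Phi(2\xi)\le c\,\Phi(\xi)$ for some $c$ and all large $|\xi|$. Throughout, $\Phi$ and $\Psi$ are $n$-dimensional Young functions with $\Phi\le\Psi$.

Let $f$ be a Carath\'eodory function. A function $u\in W^{1,1}_{\rm loc}(\Omega)$ is a \emph{local quasi-minimizer} of $\mathcal F$ if $\Phi(\nabla u)$ and $f(x,u,\nabla u)$ are locally integrable and, for some $Q\ge1$,
\begin{equation}\label{qmin}
\mathcal F(u,\{\varphi\ne0\})\le Q\,\mathcal F(u+\varphi,\{\varphi\ne0\})
\end{equation}
for every compactly supported $\varphi\in W^{1,1}(\Omega)$ that makes the integrand on the right-hand side integrable. Local minimizers correspond to $Q=1$. Inequality \eqref{qmin} is often written over ${\rm supp}\,\varphi$. This makes no difference if $Q=1$, and \eqref{qmin} is the form actually used in \cite{CiSch}.

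Consider first integrands $f=f(x,\xi)$ such that, for some $L\ge1$ and a.e. $x\in\Omega$,
\begin{equation}\label{growth0}
f(x,\cdot)\text{ is convex}\qquad\text{and}\qquad \Phi(\xi)-L\le f(x,\xi)\le L\Psi(\xi)+L\quad\text{for }\xi\in\rn .
\end{equation}
The normalization $\Phi\le\Psi$ is harmless, since \eqref{growth0} allows one to replace $\Psi$ with $\Phi+\Psi$. For $\lambda>0$ and $e\in\mathbb S^{n-1}$ set
$$a(\lambda,e)=\max\{\xi\cdot e:\Phi(\xi)\le\lambda\},\qquad b(\lambda,e)=\max\{\xi\cdot e:\Psi(\xi)\le\lambda\}.$$
Our balance condition requires that, for some constant $c$,
\begin{equation}\label{balance}
\HN\big(\{\Phi\le\lambda\}\cap e^\perp\big)\le c\,\lambda\, b(\lambda,e)^{n-1}\qquad\text{for all }\lambda\ge1\text{ and }e\in\mathbb S^{n-1}.
\end{equation}
By inequality \eqref{brunn} below, an equivalent form is
\begin{equation}\label{balance2}
|\{\Phi\le\lambda\}|\le c\,\lambda\, a(\lambda,e)\,b(\lambda,e)^{n-1}\qquad\text{for all }\lambda\ge1\text{ and }e\in\mathbb S^{n-1}.
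\end{equation}

\begin{theorem}\label{T1}
Assume that $\Phi$ is superlinear and that $\Psi\in\Delta_2$ near infinity. The following assertions are equivalent.
\begin{itemize}
\item[(i)] Condition \eqref{balance} holds.
\item[(ii)] For every open set $\Omega$ and every $f$ satisfying \eqref{growth0}, all local quasi-minimizers of $\mathcal F$ are locally bounded.
\item[(iii)] For every $n$-dimensional Young function $F$ with $\Phi\le F\le\Psi$, all local minimizers of $\int F(\nabla u)\,dx$ in the unit ball are locally bounded.
\end{itemize}
\end{theorem}

The choice $\Phi=\Psi$ in \eqref{balance2} gives a criterion for a single functional.

\begin{corollary}
Let $F$ be a superlinear $n$-dimensional Young function such that $F\in\Delta_2$ near infinity, and let $r(\lambda)$ be the inradius of $\{F\le\lambda\}$. All local minimizers of $\int F(\nabla u)\,dx$ are locally bounded if and only if
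$$\sup_{\lambda\ge1}\frac{|\{F\le\lambda\}|}{\lambda\, r(\lambda)^n}<\infty .$$
\end{corollary}

The sufficiency of \eqref{balance} does not depend on superlinearity, and persists for integrands depending on $u$. Let $E:[0,\infty)\to[0,\infty)$ be non-decreasing, with $E\in\Delta_2$ near infinity. Assume that, for a.e. $x$ and all $t,\xi$,
\begin{equation}\label{growth}
\Phi(\xi)-E(|t|)-L\le f(x,t,\xi)\le L\Psi(\xi)+E(|t|)+L .
\end{equation}
As in \cite{CiSch}, we impose one of two structure conditions, for a.e. $x$:
\begin{gather}
(t,\xi)\mapsto f(x,t,\xi)\text{ is convex;}\label{S1}\\
f(x,t,\cdot)\text{ is convex for every $t$, and }f(x,t,\xi)\le Lf(x,s,\xi)+E(|s|)+L\text{ if }|t|\le|s|.\label{S2}
\end{gather}
The growth of $E$ is restricted by
\begin{equation}\label{Econd}
E\Big(\big(|\{\Phi\le\lambda\}|/\lambda\big)^{1/n}\Big)\le L\lambda\qquad\text{for }\lambda\ge1 .
\end{equation}

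\begin{theorem}\label{T2}
Assume that $\Psi,E\in\Delta_2$ near infinity and that \eqref{balance} and \eqref{Econd} hold. If $f$ satisfies \eqref{growth} and either \eqref{S1} or \eqref{S2}, then every local quasi-minimizer of the functional \eqref{F} is locally bounded in $\Omega$.
\end{theorem}

The doubling of $\Psi$, also assumed in \cite{CiSch}, is essential to our proof of sufficiency. It plays no role in the proof of necessity. We make no claim about the necessity of \eqref{Econd}.

Condition \eqref{balance} says that a thin tube in the direction $e$, on which $u$ is large, either carries a definite amount of energy or can be cut at a profit. When it fails, a comparison of energies shows that suitable tubes survive minimization. The geometry is that of the Giaquinta--Marcellini examples, but no explicit solution is needed.

The harder part is sufficiency. We keep the scheme of \cite{HiSch,CiSch}, namely De Giorgi's iteration with cut-off functions that depend on the solution. Their optimization over spheres, however, discards all directional information. Moreover, the axes of $\{\Phi\le\lambda\}$ and $\{\Psi\le\lambda\}$ may differ and may turn as $\lambda$ grows, so that no fixed family of hypersurfaces suits all $\lambda$. We therefore do not slice. Each dyadic layer of $u$ gets its own cut-off function. This is a distance function, as in the theory of extremal length \cite{Zi}, for a Finsler metric that records how thin the layer is near each point. The point is to show that the places where the layer is thick create no short cuts. This follows from a combinatorial estimate for chains of convex cells (Lemma \ref{L:chain}) and a gap property of pairs of norms in finite dimensions (Lemma \ref{L:gap}). No Orlicz--Sobolev inequality is used.

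\begin{example}
Let $\Phi(\xi)=A(|\xi|)$ and $\Psi(\xi)=B(|\xi|)$, with $B\in\Delta_2$ near infinity. Condition \eqref{balance} reads
\begin{equation}\label{radial}
A^{-1}(\lambda)\le c\,\lambda^{\frac1{n-1}}B^{-1}(\lambda)\qquad\text{for }\lambda\ge1,
\end{equation}
and always holds if $n=2$. The Sobolev conjugate of $A$ in dimension $m\geq 2$ is $A_m=A\circ H_m^{-1}$, where
$$H_m(s)=\Big(\int_0^s\big(t/A(t)\big)^{\frac1{m-1}}dt\Big)^{\frac{m-1}m}$$
and $A$ is taken to be linear near $0$; see \cite{Ci1}. For $n\ge3$, the assumption on $B$ in \cite{CiSch} amounts to $H_{n-1}(A^{-1}(\lambda))\le cB^{-1}(\lambda)$ for large $\lambda$. It implies \eqref{radial}, since $H_m(s)\ge sA(s)^{-1/m}$. Conversely, by \eqref{radial}, the part of the integral defining $H_{n-1}$ where $2^{j-1}<A(t)\le2^j$ is at most $cB^{-1}(2^j)^{\frac{n-1}{n-2}}$. These numbers grow at least geometrically, so the two conditions are equivalent. The lower bound for $H_n$ also shows that the assumption $E(t)\le A_n(Lt)$ of \cite{CiSch} implies \eqref{Econd}. Thus Theorem \ref{T2} contains both theorems of \cite{CiSch}, and Theorem \ref{T1} shows that their condition on $B$ cannot be weakened for any superlinear $A$.
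\end{example}

\begin{example}
Let $\Phi(\xi)=\sum_iA_i(|\xi_i|)$ and $\Psi(\xi)=\sum_iB_i(|\xi_i|)$. The sublevel sets are comparable to coordinate boxes, and every unit vector has a component of modulus at least $n^{-1/2}$. Hence it suffices to test \eqref{balance2} on the coordinate directions, and the condition becomes
$$\prod_{i\ne j}A_i^{-1}(\lambda)\le c\,\lambda\,B_j^{-1}(\lambda)^{n-1}\qquad\text{for }\lambda\ge1\text{ and }j=1,\dots,n.$$
For bounds $\sum_i|\xi_i|^{p_i}$ and $\sum_i|\xi_i|^{q_i}$, with $1<p_i\le q_i$, local boundedness therefore holds in the whole class if and only if
$$\sum_{i\ne j}\Big(\frac1{p_i}-\frac1{q_j}\Big)\le1\qquad\text{for }j=1,\dots,n .$$
The choice $q_i=p_i$ gives the range of \cite{FuSb}, and $p_i=p$, $q_i=q$ that of \cite{HiSch}. If $p_1\le\dots\le p_n\le q$ and all $q_i$ equal $q$, the condition is $\sum_{i<n}(\frac1{p_i}-\frac1q)\le1$, whereas in \cite{CMM} the sum runs over all $i$. For instance, for $n=3$ and $(p_1,p_2,p_3)=(\frac32,2,3)$, both \cite{CMM} and \cite{HiSch} require $q\le6$, while the exact range is $q\le12$.
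\end{example}

\section{Young functions and convex bodies}\label{sec:bodies}

We denote by $\B_r$ the open ball with centre $0$ and radius $r$, by $v_P$ the mean value of $v$ over a set $P$, and we put $n'=\frac n{n-1}$. Constants $c$ may change from line to line and depend only on $n,\Phi,\Psi,E,L,Q$.

Two classical facts are needed; see \cite{Sch}. By John's theorem, every norm $N$ on $\R^m$ satisfies $N'\le N\le\sqrt m\,N'$ for some norm $N'$ induced by a scalar product. Consequently, the product of the volumes of a symmetric convex body and of its polar lies between two positive constants depending only on $m$. Next, among parallel sections of a symmetric convex body $K\subset\rn$ the central one is the largest. Together with the comparison with a double cone, this gives
\begin{equation}\label{brunn}
\frac2n\le\frac{|K|}{\HN(K\cap e^\perp)\,\max_{\xi\in K}\xi\cdot e}\le2\qquad\text{for }e\in\mathbb S^{n-1}.
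\end{equation}

From now until the end of Section \ref{sec:suff}, the hypotheses of Theorem \ref{T2} are in force. Replacing $E$ with $E+1$ and enlarging $L$, we may assume that $E\ge1$. Fix an integer $q\ge1$ such that
$$\Psi(2\xi)\le2^q\max\{\Psi(\xi),1\}\quad\text{for }\xi\in\rn,\qquad E(2t)\le2^qE(t)\quad\text{for }t\ge0 .$$
Iteration and convexity yield
\begin{equation}\label{doubling}
\Psi(s\xi)\le2^q(s+s^q)\max\{\Psi(\xi),1\}\quad\text{for }s\ge0,\qquad E(st)\le(2s)^qE(t)\quad\text{for }s\ge1 .
\end{equation}
Moreover, $|\xi|\le c(\Phi(\xi)+1)\le c(\Psi(\xi)+1)$.

For each integer $j\ge0$, define two norms, a convex body and a number by
$$N_j(z)=\max_{\Phi(\xi)\le2^j}\xi\cdot z,\qquad M_j(z)=\max_{\Psi(\xi)\le2^j}\xi\cdot z,\qquad D_j=\{N_j\le1\},\qquad w_j=2^j|D_j| .$$
Convexity and the choice of $q$ give
\begin{equation}\label{nested}
D_{j+1}\subset D_j\subset2D_{j+1},\qquad \tfrac12\le\frac{w_j}{w_{j+1}}\le2^{n-1},\qquad M_j\le M_{j+1},\qquad 2M_j\le M_{j+q},\qquad M_j\le N_j .
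\end{equation}
Since $D_j$ is the polar of $\{\Phi\le2^j\}$, condition \eqref{balance2} provides a constant $\Gamma\ge\max\{1,|\B_1|^{-1}\}$ such that
\begin{equation}\label{key}
|z|^n\le\Gamma\,w_j\,M_j(z)^{n-1}N_j(z)\qquad\text{for }z\in\rn\text{ and }j\ge0 .
\end{equation}
In particular,
\begin{equation}\label{diam}
|z|^n\le\Gamma\,w_j\,\tau^n\qquad\text{for }z\in\tau D_j .
\end{equation}
Similarly, \eqref{Econd} and \eqref{doubling} imply that
\begin{equation}\label{Ej}
E(w_j^{-1/n})\le c\,2^j\qquad\text{for }j\ge0.
\end{equation}

The following Poincar\'e inequality is the only way in which the lower bound $\Phi$ controls oscillations.

\begin{lemma}\label{L:poincare}
Let $P=x+\tau D_j$, let $v$ be of class $W^{1,1}$ near $P$, and let $P'\subset P$ have positive measure. Then
$$|v_{P'}-v_P|\le2^{n+1}\,\frac{|P|}{|P'|}\,\tau\Big(1+2^{-j}\fint_P\Phi(\nabla v)\,dy\Big).$$
\end{lemma}

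\begin{proof}
If $\Phi(\xi)>2^j$, then $\Phi(2^j\xi/\Phi(\xi))\le2^j$. Hence $|\xi\cdot z|\le(1+2^{-j}\Phi(\xi))N_j(z)$ for all $\xi,z$. With $G=1+2^{-j}\Phi(\nabla v)$, we obtain
$$|v(y)-v(z)|\le2\tau\int_0^1G((1-s)y+sz)\,ds\qquad\text{for a.e. }(y,z)\in P\times P.$$
Average over $P\times P$, changing variables in $z$ if $s\ge\frac12$ and in $y$ otherwise. This gives $\fint_P|v-v_P|\le2^{n+1}\tau\fint_PG$, and the claim follows.
\end{proof}

\section{Geometric lemmas}\label{sec:geom}

By Young's inequality, a bound like \eqref{key} allows one to trade one norm against the other. The first lemma shows that, at a suitable threshold, the rate of exchange is as good as we wish.

\begin{lemma}\label{L:gap}
Let $M$ and $N$ be norms on $\rn$ such that $|z|^n\le M(z)^{n-1}N(z)$ for all $z$. Let $\kappa>1$ and $s\ge0$. Then there exists $\sigma\in[s,\kappa^ns]$ such that
$$|z|\le n^{3/2}\big(2^\sigma M(z)+2^{-\kappa\sigma}N(z)\big)\qquad\text{for }z\in\rn .$$
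\end{lemma}

\begin{proof}
Approximate $M$ and $N$ according to John's theorem, and choose a basis $z_1,\dots,z_n$ that is orthogonal for both scalar products, with $|z_k|=1$. For $z=\sum_kt_kz_k$ we then have
$$|t_k|M(z_k)\le\sqrt n\,M(z),\qquad|t_k|N(z_k)\le\sqrt n\,N(z).$$
The $n+1$ intervals $[2^{-\kappa^{l+1}s},2^{-\kappa^ls})$, $l=0,\dots,n$, are pairwise disjoint, so one of them contains none of the numbers $M(z_k)$. Let $\sigma=\kappa^ls$ for this $l$. If $M(z_k)\ge2^{-\sigma}$, then $|t_k|\le\sqrt n\,2^\sigma M(z)$. Otherwise $M(z_k)<2^{-\kappa\sigma}\le1$. In this case $N(z_k)\ge M(z_k)^{1-n}\ge2^{\kappa\sigma}$, and $|t_k|\le\sqrt n\,2^{-\kappa\sigma}N(z)$. It remains to use that $|z|\le\sum_k|t_k|$.
\end{proof}

Fix $h>0$ and norms $m_0\le m_1\le\dots\le m_{\bar J}$ on $\rn$, with $m_{\bar J}(z)\ge|z|$. A \emph{cell of order $j$ and price $\pi$} is a translate of $hD_j$, labelled with $j\in\{0,\dots,\bar J\}$ and with a number $\pi\ge0$ such that
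\begin{equation}\label{price}
|z|\le m_j(z)+\pi\qquad\text{for }z\in2hD_j .
\end{equation}

\begin{lemma}\label{L:chain}
Let $\rho,\delta>0$, and let a finite family of cells be given whose prices add up to at most $\delta/2$. Then there exists a Lipschitz function $\eta$ on $\rn$ such that
\begin{equation}\label{eta}
0\le\eta\le1,\qquad\eta=1\text{ in }\B_\rho,\qquad\eta=0\text{ outside }\B_{\rho+\delta},
\end{equation}
and
$$\nabla\eta(x)\cdot z\le\tfrac2\delta\,m_j(z)\qquad\text{for all }z\in\rn .$$
The last inequality holds for a.e. $x$ in each cell of order $j$, and for a.e. $x\in\rn$ if $j=\bar J$.
\end{lemma}

\begin{proof}
A \emph{chain} is a sequence of points $x_0,\dots,x_T$ in which each step $t\in\{1,\dots,T\}$ is either free or assigned to a cell containing both $x_{t-1}$ and $x_t$. A free step has length $m_{\bar J}(x_t-x_{t-1})$. A step assigned to a cell of order $j$ has length $m_j(x_t-x_{t-1})$. We claim that
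\begin{equation}\label{chain}
|x_T-x_0|\le(\text{length of the chain})+(\text{sum of the prices of the cells used}),
\end{equation}
where each cell is counted once, however often it is used.

We argue by induction on $T$. The claim is clear if no cell is used. Otherwise, let $P$ be a used cell of least order, say $j$, and let $\pi$ be its price. Consider the pairs $s\le s'$ such that steps $s$ and $s'$ are assigned to one and the same cell, and all steps assigned to $P$ lie in $[s,s']$. Such pairs exist. Choose one for which $s'-s$ is largest.

The vector $z=x_{s'}-x_{s-1}$ joins two points of a cell of order at least $j$, so $z\in2hD_j$ by \eqref{nested}. Every step is measured in a norm not smaller than $m_j$. Hence, by \eqref{price}, $|z|$ is at most $\pi$ plus the total length of the steps $s,\dots,s'$. The chains $x_0,\dots,x_{s-1}$ and $x_{s'},\dots,x_T$ do not use $P$. By the maximality of $s'-s$, no cell is used by both of them. The induction hypothesis, applied to these two chains, now yields \eqref{chain}.

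Let $\ell(x)$ be the infimum of the lengths of chains from $\B_\rho$ to $x$. Then $\ell=0$ in $\B_\rho$, and $\ell\ge\delta/2$ outside $\B_{\rho+\delta}$ by \eqref{chain}. Furthermore, $|\ell(x)-\ell(y)|\le m_j(x-y)$ if $j=\bar J$, or if $x$ and $y$ lie in a common cell of order $j$. The function $\eta=(1-2\ell/\delta)_+$ has the required properties.
\end{proof}

Finally, we recall \cite[Lemma 6.1]{Giu}.

\begin{lemma}\label{L:hole}
Let $Z\ge0$ be bounded on $[r_1,r_2]$, and let $\vartheta\in[0,1)$, $\nu>0$, $C\ge0$. If $Z(s)\le\vartheta Z(r)+C(r-s)^{-\nu}$ whenever $r_1\le s<r\le r_2$, then $Z(r_1)\le c(\vartheta,\nu)\,C\,(r_2-r_1)^{-\nu}$.
\end{lemma}

\section{Proof of Theorem \ref{T2}}\label{sec:suff}

Set
$$\kappa=nq+2,\qquad\beta=q\kappa^n,\qquad\nu=qn',\qquad\e=\frac1{n(n-1)} .$$
In the next three lemmas, $R\in(\frac12,1]$ and $v\in W^{1,1}(\B_R)$ is nonnegative. We put
$$g=\big(\Phi(\nabla v)+2\big)\chi_{\{v>0\}},\qquad Y=\int_{\B_R}g\,dx,\qquad d=(\Gamma Y)^{1/n},$$
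extend $g$ by $0$ outside $\B_R$, and assume that $0<d\le R-\frac12$. Then $Y\le\min\{1,|\B_{1/2}|\}$. In particular, $v$ vanishes on at least half of $\B_R$, and the Sobolev--Poincar\'e inequality in $W^{1,1}$ gives
\begin{equation}\label{sob}
\|v\|_{L^{n'}(\B_R)}\le cY .
\end{equation}
Given a height $h>0$, define for $x\in\rn$
$$\mu_j(x)=2^{-j}\fint_{x+hD_j}g\,dy=\frac1{w_jh^n}\int_{x+hD_j}g\,dy$$
and
\begin{equation}\label{J}
J_h(x)=\inf\big\{J\in\mathbb N\cup\{0\}:\ \mu_j(x)>2^{-(J-j)/\beta}\text{ for some }0\le j\le J\big\},
\end{equation}
where $\inf\emptyset=\infty$. Roughly speaking, $2^{J_h(x)}$ is the energy density that $v$ needs near $x$ in order to rise to the height $h$. Lemma \ref{L:cut} produces a cut-off function whose cost is bounded by this density, and Lemma \ref{L:int} shows that the density is integrable where $v$ is large.

\begin{lemma}\label{L:cut}
Let $h,\rho,\delta>0$. There exists a Lipschitz function $\eta$ satisfying \eqref{eta} and such that
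$$\Psi\big(h\nabla\eta(x)/\theta\big)\le2^{J_h(x)}\quad\text{for a.e. }x\in\rn,\qquad\text{where }\theta=c\,(Y/\delta^n)^{\frac1{n-1}} .$$
\end{lemma}

\begin{proof}
Let $\Lambda>0$ be a number to be chosen, and set $m_j=2n^{3/2}\Lambda M_j/h$. By \eqref{nested}, there exists $\bar J$ such that $m_{\bar J}(z)\ge|z|$ for all $z$.

\step{1}{Selection of disjoint sets} Fix $i\in\{0,\dots,\bar J\}$. Consider all sets $x+hD_j$ with $0\le j\le\bar J-i$ and $\mu_j(x)>2^{-i/\beta}$. Select a maximal disjoint family among those with $j=0$. Enlarge it to a maximal disjoint family by adding sets with $j=1$, and so on. The resulting family $\mathcal G_i$ is finite, and
\begin{equation}\label{vitali}
\sum_{x'+hD_{j'}\in\mathcal G_i}w_{j'}h^n\le2^{i/\beta}Y .
\end{equation}
Each of the sets $x+hD_j$ under consideration meets some $x'+hD_{j'}\in\mathcal G_i$ with $j'\le j$. Hence $x\in x'+2hD_{j'}$.

\step{2}{Construction of the cells} Let $x'+hD_j\in\mathcal G_i$. By \eqref{key}, Lemma \ref{L:gap} applies with
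$$M=\Lambda M_j/h,\qquad N=\Gamma w_j(h/\Lambda)^{n-1}N_j,\qquad s=i/\beta .$$
It provides a number $\sigma\in[i/\beta,i/q]$. Set $j^*=j+q\lfloor\sigma\rfloor$. Then $j^*\le j+i\le\bar J$, and $2^\sigma M_j\le2M_{j^*}$ by \eqref{nested}. If $z\in2hD_{j^*}$, then $N_j(z)\le2h$, and therefore
$$|z|\le m_{j^*}(z)+\pi,\qquad\text{where }\pi=2n^{3/2}\Gamma\,2^{-\kappa\sigma}\Lambda^{1-n}w_jh^n .$$
Thus the translates of $hD_{j^*}$ are cells of order $j^*$ and price $\pi$. Since $2D_j\subset2^{q\sigma+1}D_{j^*}$, a comparison of volumes shows that $x'+2hD_j$ can be covered by at most $5^n2^{nq\sigma}$ of them. As $\kappa=nq+2$ and $\sigma\ge i/\beta$, their total price is at most $c\,2^{-2i/\beta}\Lambda^{1-n}w_jh^n$.

\step{3}{Conclusion} Collect the cells obtained for all $i$ and all members of $\mathcal G_i$. By \eqref{vitali}, their prices add up to at most
$$c\,\Lambda^{1-n}Y\sum_{i\ge0}2^{-i/\beta}=c_1\Lambda^{1-n}Y,$$
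with $c_1$ independent of $\Lambda$, $h$ and $\bar J$. Choose $\Lambda=(2c_1Y/\delta)^{1/(n-1)}$, and let $\eta$ be the function from Lemma \ref{L:chain}.

Suppose that $J_h(x)=J\le\bar J$. By \eqref{J}, we have $\mu_j(x)>2^{-i/\beta}$ for some $i,j\ge0$ with $i+j=J$. By Steps 1 and 2, the point $x$ lies in a cell of order at most $J$. Consequently, for a.e. $x\in\rn$,
$$h\nabla\eta(x)\cdot z\le\theta\,M_{\min\{J_h(x),\bar J\}}(z)\quad\text{for all }z,\qquad\text{with }\theta=4n^{3/2}\Lambda/\delta .$$
Since $M_j$ is the support function of the closed convex set $\{\Psi\le2^j\}$, the claim follows.
\end{proof}

The proof of the next lemma combines a telescoping argument in the spirit of Hedberg \cite{He} with Maz'ya's truncation method \cite{Maz}.

\begin{lemma}\label{L:int}
There exists a constant $c_0$ such that, if $h>0$ and $t\ge c_0h$, then
$$\int_{\{v>2t\}\cap\B_{R-d}}\big(2^{J_h}-1\big)\,dx\le c\,\frac ht\int_{\{t<v<2t\}}\Phi(\nabla v)\,dx .$$
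\end{lemma}

\begin{proof}
Set $\bar v=\min\{(v-t)_+,t\}$ and $\bar g=\Phi(\nabla\bar v)$, extended by $0$ outside $\B_R$. Then $\bar g\le g$, and $\int\bar g$ is the integral on the right-hand side of the statement.

\step{1}{A pointwise estimate} Let $x\in\B_{R-d}$ be a Lebesgue point of $\bar v$ with $\bar v(x)=t$, and let $0\le J<J_h(x)$. We claim that
\begin{equation}\label{pointwise}
t\le c_2h\Big(1+\sum_{l\ge2}2^{-l-J}\fint_{x+2^{-l}hD_J}\bar g\,dy\Big).
\end{equation}
For $0\le j\le J$, define $\tau_j>0$ and $P_j$ by
$$\tau_j^n=\min\big\{2^{-(J-j)/\beta}h^n,\ Y/w_j\big\},\qquad P_j=x+\tau_jD_j .$$
By \eqref{diam}, we have $P_j\subset\B_R$. Since $J<J_h(x)$, definition \eqref{J} gives $\mu_j(x)\le2^{-(J-j)/\beta}$. Hence
\begin{equation}\label{avg}
\int_{P_j}g\,dy\le\min\{\mu_j(x)w_jh^n,\,Y\}\le w_j\tau_j^n=2^j|P_j| .
\end{equation}
By \eqref{nested}, $\frac12\le\tau_{j+1}/\tau_j\le2$. Thus $x+\frac12\tau_jD_{j+1}$ is contained in both $P_j$ and $P_{j+1}$, and fills at least the fraction $4^{-n}$ of each. Lemma \ref{L:poincare} and \eqref{avg} yield
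$$|\bar v_{P_{j+1}}-\bar v_{P_j}|\le c\,\tau_j .$$
Since $g\ge2$ where $v>0$, inequality \eqref{avg} with $j=0$ shows that $\bar v$ vanishes on at least half of $P_0$. Hence $\bar v_{P_0}\le c\,\tau_0$, by Lemma \ref{L:poincare} again. Altogether,
$$\bar v_{P_J}\le c\sum_{j=0}^J\tau_j\le c\,h\sum_{j=0}^J2^{-(J-j)/(n\beta)}\le c\,h .$$

Next, set $P^l=x+2^{-l}hD_J$, and let $l_0$ be the least integer $l\ge2$ such that $2^{-l}h\le\tau_J$. Then $2^{-l_0}h\ge\tau_J/4$. Lemma \ref{L:poincare} gives $|\bar v_{P^{l_0}}-\bar v_{P_J}|\le c\,h$ and
$$|\bar v_{P^{l+1}}-\bar v_{P^l}|\le c\,2^{-l}h\Big(1+2^{-J}\fint_{P^l}\bar g\,dy\Big)\qquad\text{for }l\ge l_0 .$$
As $\bar v_{P^l}\to t$ when $l\to\infty$, inequality \eqref{pointwise} follows.

Choose $c_0=2c_2$. Since $t\ge c_0h$ and $\sum_{l\ge2}2^{-l/2}<2$, we infer from \eqref{pointwise} that $x$ belongs, for some $l\ge2$, to the set
$$Z_{J,l}=\Big\{x\in\rn:\ J_h(x)>J,\ \fint_{x+2^{-l}hD_J}\bar g\,dy>\frac t{2c_0h}\,2^{J+l/2}\Big\}.$$

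\step{2}{Bounded overlap} Let $U_{J,l}$ be the union of the interiors of the sets $x+2^{-l}hD_J$ with $x\in Z_{J,l}$. By Fubini's theorem,
\begin{equation}\label{weak}
2^J|Z_{J,l}|\le\frac{2c_0h}t\,2^{-l/2}\int_{U_{J,l}}\bar g\,dy .
\end{equation}
Suppose that $U_{J,l}$ meets $U_{J',l}$, where $J<J'$. Then there exist $x\in Z_{J,l}$ and $x'\in Z_{J',l}$ with $x-x'\in2^{1-l}hD_J$. Since $l\ge2$, we have $x+2^{-l}hD_J\subset x'+hD_J$. Therefore,
$$\mu_J(x')\ge2^{-ln-J}\fint_{x+2^{-l}hD_J}\bar g\,dy\ge2^{-ln}.$$
On the other hand, $\mu_J(x')\le2^{-(J'-J)/\beta}$, because $J'<J_h(x')$. Hence $J'-J\le\beta nl$. For fixed $l$, each point thus lies in at most $\beta nl+1$ of the sets $U_{J,l}$.

\step{3}{Summation} We have $2^{J_h}-1=\sum_{J\ge0}2^J\chi_{\{J_h>J\}}$. By Steps 1 and 2, the integral to be estimated is at most
$$\sum_{l\ge2}\sum_{J\ge0}2^J|Z_{J,l}|\le\frac{2c_0h}t\sum_{l\ge2}(\beta nl+1)2^{-l/2}\int\bar g\,dy\le c\,\frac ht\int\bar g\,dy .\qedhere$$
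\end{proof}

We now glue the cut-off functions of the different layers.

\begin{lemma}\label{L:trial}
\begin{itemize}
\item[(i)] Let $\rho,\delta>0$ and $\rho+\delta\le R-d$. There exist $\phi\in W^{1,1}(\B_R)$ and measurable functions $\alpha:\B_R\to[0,1]$ and $\zeta:\B_R\to\rn$ such that
$$0\le\phi\le v,\qquad\phi=v\text{ in }\B_\rho,\qquad\phi=0\text{ outside }\B_{\rho+\delta},\qquad\nabla\phi=\alpha\nabla v+\zeta,$$
and
\begin{equation}\label{cost}
\int_{\B_R}\Psi(\zeta)\,dx\le c\,\delta^{-\nu}\big(Y^{n'}+|\{v>0\}\cap\B_{\rho+\delta}|\big).
\end{equation}
\item[(ii)] One has $\displaystyle\int_{\{v>1\}\cap\B_{R-d}}E(v)\,dx\le c\,Y^{1+\e}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $j\ge0$, set
$$h_j=\frac{2^{j-1}}{c_0},\qquad V_j=\{2^j<v\le2^{j+1}\}\cap\B_{R-d},\qquad Y_j=\int_{\{2^{j-1}<v<2^j\}}\Phi(\nabla v)\,dx .$$
Note that $\sum_jY_j\le Y$, and that $\sum_j2^j|V_j|\le cY$ by \eqref{sob}. Lemma \ref{L:int}, with $t=2^{j-1}$ and $h=h_{j-k}$, shows that
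\begin{equation}\label{layers}
\int_{V_j}2^{J_{h_{j-k}}}\,dx\le|V_j|+c\,2^{-k}Y_j\qquad\text{for }0\le k\le j .
\end{equation}

\smallskip\noindent\emph{Part (i).} Let $T_{-1}(s)=\min\{s,1\}$, and $T_i(s)=\min\{(s-2^i)_+,2^i\}$ for $i\ge0$. Then $\sum_{i\ge-1}T_i(s)=s$ for $s\ge0$. Let $\eta_{-1}$ satisfy \eqref{eta} and $|\nabla\eta_{-1}|\le1/\delta$. For $i\ge0$, let $\eta_i$ be given by Lemma \ref{L:cut} with $h=h_i$; the number $\theta$ does not depend on $i$. Define
$$\phi=\sum_{i\ge-1}\eta_iT_i(v),\qquad\alpha=\sum_{i\ge-1}\eta_iT_i'(v),\qquad\zeta=\sum_{i\ge-1}\zeta_i,\quad\text{where }\zeta_i=T_i(v)\nabla\eta_i .$$
Here $T_i'$ is taken to be $0$ at the corners of $T_i$, so that $0\le\alpha\le1$. For $i\ge0$, the field $\zeta_i$ vanishes a.e. outside $\bigcup_{j\ge i}V_j$.

Let $\omega_k=\frac14(k+1)^{-2}$, so that $\sum_{k\ge0}\omega_k<\frac12$. Put
$$\Xi=\tfrac12\Psi(2\zeta_{-1})+\sum_{j\ge0}\chi_{V_j}\sum_{k=0}^j\omega_k\Psi(\zeta_{j-k}/\omega_k).$$
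By convexity, $\Psi(\zeta)\le\Xi$. Also, $\sum_i|\zeta_i|\le c(\Xi+1)$. The first term of $\Xi$ is at most $c\,\delta^{-q}$ and vanishes outside $\{v>0\}\cap\B_{\rho+\delta}$. Since $T_i\le2c_0h_i$, Lemma \ref{L:cut} and \eqref{doubling} give
$$\omega_k\Psi(\zeta_{j-k}/\omega_k)\le c\,(\theta+\theta^q)(k+1)^{2q}\,2^{J_{h_{j-k}}}.$$
By \eqref{layers}, the integral of the second term of $\Xi$ is thus at most
$$c\,(\theta+\theta^q)\sum_{j\ge0}\sum_{k=0}^j(k+1)^{2q}\big(|V_j|+2^{-k}Y_j\big)\le c\,(\theta+\theta^q)\sum_{j\ge0}\big(2^j|V_j|+Y_j\big)\le c\,(\theta+\theta^q)\,Y .$$
As $Y,\delta\le1$, we have $\theta+\theta^q\le c\,\delta^{-\nu}Y^{1/(n-1)}$. This proves \eqref{cost}. It also shows that $\sum_i|\zeta_i|$ is integrable. Hence the series defining $\phi$ converges in $W^{1,1}(\B_R)$, and $\nabla\phi=\alpha\nabla v+\zeta$.

\smallskip\noindent\emph{Part (ii).} Let $s\ge0$ be the integer such that $2^{-s-1}<Y^{1/n}\le2^{-s}$. Let $x\in V_i$ and $J=J_{h_i}(x)$, which is finite for a.e. such $x$ by \eqref{layers}. By \eqref{J}, there exists $j\le J$ such that $Y>2^{-(J-j)/\beta}w_jh_i^n$. Together with \eqref{nested}, this gives
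$$v(x)\le4c_0h_i\le c\,2^{\frac{J-j}{n\beta}}\,2^{-s}w_j^{-1/n}\le c\,2^{\frac{J-j}{n\beta}}\,w_{(j-s)_+}^{-1/n}.$$
We use \eqref{doubling}, \eqref{Ej} and the inequality $n\beta\ge2q$ to deduce that
$$E(v(x))\le c\,2^{(J-j)/2}\,2^{(j-s)_+}\le c\,\big(2^{J-s}+2^{J/2}\big)\le c\,\big(Y^{1/n}2^J+Y^{-1/n}\big).$$
Integrate over $V_i$ and sum over $i$, using \eqref{layers} with $k=0$. Since $|\{v>1\}|\le cY^{n'}$ by \eqref{sob}, the result is at most $c\,(Y^{1+1/n}+Y^{n'-1/n})\le c\,Y^{1+\e}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
If $0<r\le1$, then $u(x_0+r\,\cdot)/r$ is a local quasi-minimizer for the integrand $f(x_0+rx,rt,\xi)$, which satisfies the same assumptions. So does $f(x,-t,-\xi)$, the integrand associated with $-u$. Hence we may assume that $\B_1\Subset\Omega$, and it suffices to bound $u$ from above in $\B_{1/2}$. For $k\ge0$ and $r\le1$, set
$$\mathcal A_{k,r}=\{u>k\}\cap\B_r,\qquad Y(k,r)=\int_{\mathcal A_{k,r}}\big(\Phi(\nabla u)+2\big)\,dx .$$

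\step{1}{Caccioppoli inequality} Let $\frac12\le\rho<R\le1$ and $R'=(\rho+R)/2$. We claim that, if
\begin{equation}\label{small}
\Gamma\,Y(k,R)\le(R-R')^n,
\end{equation}
then
\begin{equation}\label{cacc}
Y(k,\rho)\le c\,(R-\rho)^{-\nu}\,\mathcal I,\qquad\text{where }\mathcal I=Y(k,R)^{n'}+\int_{\mathcal A_{k,R'}}E(u)\,dx .
\end{equation}
We may assume that $Y(k,R)>0$. By \eqref{small}, Lemma \ref{L:trial} applies to $v=(u-k)_+$, and $R'\le R-d$. Its part (ii) and \eqref{doubling} show that $\mathcal I<\infty$. On $\mathcal A_{k,R'}$ define
$$\Theta=f(x,u,\nabla u)+E(u)+L+2 .$$
This function is integrable, and $\Theta\ge\Phi(\nabla u)+2$ by \eqref{growth}. Put $Z(r)=\int_{\mathcal A_{k,r}}\Theta\,dx$ for $r\le R'$.

Fix $\rho\le s<r\le R'$. To exploit convexity, we need a trial function that lowers all layers of $u$ at comparable rates at each point. We obtain it by superposition. For $m\ge0$ let $r_m=r-2^{-m}(r-s)$. Let $\phi_m,\alpha_m,\zeta_m$ be given by Lemma \ref{L:trial} for the annulus $\B_{r_{m+1}}\setminus\B_{r_m}$. Since $E\ge1$,
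\begin{equation}\label{costm}
\int_{\B_R}\Psi(\zeta_m)\,dx\le c\,2^{m\nu}(r-s)^{-\nu}\,\mathcal I .
\end{equation}
With $\gamma=2^{-\nu-1}$, define
$$\phi=(1-\gamma)\sum_{m\ge0}\gamma^m\phi_m .$$
By \eqref{costm}, this series converges in $W^{1,1}(\B_R)$. We have $0\le\phi\le v$, $\phi=v$ in $\B_s$, and $\phi=0$ outside $\B_r$. At a.e. point of $\mathcal A_{k,r}$ in the $m$-th annulus,
$$\gamma^{m+1}v\le\phi\le\gamma^mv,\qquad\nabla\phi=\alpha\nabla u+(1-\gamma)\gamma^m\zeta_m,$$
where $\alpha=(1-\gamma)\gamma^m\alpha_m+\gamma^{m+1}\in[\gamma^{m+1},\gamma^m]$. In particular, $\{\phi\ne0\}=\mathcal A_{k,r}$. At such a point,
$$\nabla(u-\phi)=(1-\alpha)\nabla u+\alpha\xi,\qquad\text{with }\xi=-(1-\gamma)\gamma^m\zeta_m/\alpha .$$
By \eqref{doubling}, $\alpha\Psi(\xi)\le\gamma^m\Psi(\zeta_m/\gamma)\le c\,\gamma^m(\Psi(\zeta_m)+1)$.

If \eqref{S1} holds, then
$$f(x,u-\phi,\nabla(u-\phi))\le(1-\alpha)f(x,u,\nabla u)+\alpha f(x,u-\phi/\alpha,\xi),$$
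and $|u-\phi/\alpha|\le u/\gamma$. If \eqref{S2} holds, then
$$f(x,u-\phi,\nabla(u-\phi))\le(1-\alpha)f(x,u-\phi,\nabla u)+\alpha f(x,u-\phi,\xi),$$
and $f(x,u-\phi,\nabla u)\le L\Theta$, since $0\le u-\phi\le u$. In both cases, \eqref{growth} and \eqref{doubling} lead to
$$f(x,u-\phi,\nabla(u-\phi))\le L\Theta+c\,\gamma^m\Psi(\zeta_m)+c\,E(u).$$
On $\mathcal A_{k,s}$ the left-hand side equals $f(x,k,0)\le c\,E(u)$. It is bounded from below by $-E(u)-L$ throughout $\mathcal A_{k,r}$. Hence $\varphi=-\phi$ is admissible in \eqref{qmin}. Using \eqref{costm} and $2^\nu\gamma=\frac12$, we arrive at
$$Z(r)\le QL\big(Z(r)-Z(s)\big)+c\,(r-s)^{-\nu}\,\mathcal I .$$
Thus $Z(s)\le(1-\frac1{QL})Z(r)+c\,(r-s)^{-\nu}\mathcal I$, and \eqref{cacc} follows from Lemma \ref{L:hole}.

\step{2}{Raising the level} Let $0\le k'<k$, and assume that \eqref{small} holds with $k'$ in place of $k$. It then holds for $k$ as well. Set $v=(u-k')_+$ and $Y=Y(k',R)$. On $\{u>k\}$ we have $u\le\frac k{k-k'}v$. Therefore, by \eqref{doubling} and Lemma \ref{L:trial}(ii),
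$$\int_{\mathcal A_{k,R'}}E(u)\,dx\le c\Big(\frac k{k-k'}\Big)^q\big(Y^{1+\e}+|\mathcal A_{k,R}|\big).$$
Furthermore, $|\mathcal A_{k,R}|\le c\,(k-k')^{-n'}Y^{n'}$ by \eqref{sob}. Since $Y\le1$ and $n'\ge1+\e$, inequality \eqref{cacc} yields
\begin{equation}\label{onestep}
Y(k,\rho)\le\frac c{(R-\rho)^\nu}\Big(\frac k{k-k'}\Big)^q\Big(1+\frac1{(k-k')^{n'}}\Big)Y(k',R)^{1+\e}.
\end{equation}

\step{3}{Iteration} Given $k_0\ge1$, set
$$k_\ell=k_0(2-2^{-\ell}),\qquad R_\ell=\tfrac12+2^{-\ell-1},\qquad y_\ell=Y(k_\ell,R_\ell),\qquad\sigma=\nu+q+n' .$$
By \eqref{onestep}, there exists a constant $c_3$, independent of $k_0$, such that
$$y_{\ell+1}\le c_3\,2^{\sigma\ell}y_\ell^{1+\e}\qquad\text{whenever }\Gamma y_\ell\le2^{-n(\ell+3)} .$$
By dominated convergence, $y_0\to0$ as $k_0\to\infty$. Choose $k_0$ so large that $\Gamma y_0\le8^{-n}$ and $c_3y_0^\e\le2^{-\sigma/\e}$. Since $\sigma/\e\ge n$, induction shows that $y_\ell\le2^{-\sigma\ell/\e}y_0$ for all $\ell$. Consequently $Y(2k_0,\frac12)=0$, that is, $u\le2k_0$ a.e. in $\B_{1/2}$.
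\end{proof}

\section{Proof of Theorem \ref{T1}}

Theorem \ref{T2}, with a constant function $E$, shows that (i) implies (ii). Clearly, (ii) implies (iii). Assuming that \eqref{balance} fails, we now construct a counterexample to (iii). The doubling of $\Psi$ will not be used.

\step{1}{The integrand} There exist $\lambda_j\ge1$ and $e_j\in\mathbb S^{n-1}$ such that, with
$$S_j=\{\Phi\le\lambda_j\}\cap e_j^\perp,\qquad b_j=b(\lambda_j,e_j),$$
one has $\lambda_jb_j^{n-1}/\HN(S_j)\to0$. Necessarily $\lambda_j\to\infty$, and hence $b_j\to\infty$. Let $\varrho_j=\max\{|\xi|:\Phi(\xi)\le\lambda_j\}$. Since $\Phi$ is superlinear, $\varrho_j/\lambda_j\to0$. After passing to a subsequence, we may assume that
\begin{equation}\label{sparse}
\sum_j\frac{\lambda_jb_j^{n-1}}{\HN(S_j)}<\infty,\qquad\text{and}\qquad\varrho_i\le b_j,\quad\frac{\lambda_i\varrho_j}{b_i}\le\lambda_j\quad\text{for }i<j .
\end{equation}
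Define
$$F(\xi)=\max\Big\{\Phi(\xi),\ \sup_j\lambda_j\Big(\frac{|\xi\cdot e_j|}{b_j}-1\Big)\Big\}.$$
If $|\xi\cdot e_j|>b_j$, then $\Psi(\xi)\ge\lambda_j|\xi\cdot e_j|/b_j$, by the convexity of $\Psi$ and the definition of $b_j$. Thus $F$ is an $n$-dimensional Young function with $\Phi\le F\le\Psi$. By \eqref{sparse},
\begin{equation}\label{FS}
F\le\lambda_j\qquad\text{on }S_j .
\end{equation}
Indeed, on $S_j$ the terms of the supremum with index $i\ge j$ are nonpositive, and those with $i<j$ are at most $\lambda_i\varrho_j/b_i$. In what follows, $\mathcal F(u)=\int_{\B_1}F(\nabla u)\,dx$.

\step{2}{The boundary datum} Set
$$\psi_j(x)=\Big(4^nb_j-\max_{\xi\in S_j}\xi\cdot x\Big)_+,\qquad\Sigma_j=\{z\in e_j^\perp\cap\B_1:\psi_j(z)>0\},\qquad\sigma_j=\HN(\Sigma_j)>0 .$$
The function $\psi_j$ is constant in the direction $e_j$, and $\nabla\psi_j\in S_j$ a.e. The set $\Sigma_j$ is contained in $4^nb_j$ times the polar of $S_j$ in $e_j^\perp$. Hence $\sigma_j\le c\,b_j^{n-1}/\HN(S_j)$, and $\sum_j\lambda_j\sigma_j<\infty$ by \eqref{sparse}. Since $|\{\psi_j>0\}\cap\B_1|\le2\sigma_j$, inequality \eqref{FS} gives
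\begin{equation}\label{upper}
\mathcal F(\psi_j)\le2\lambda_j\sigma_j .
\end{equation}
As $b_j\le\varrho_j\le c\lambda_j$, we also have $\sum_j\|\psi_j\|_{W^{1,1}(\B_1)}<\infty$. Almost every point of $\B_1$ lies in finitely many of the sets $\{\psi_j>0\}$. It follows that $\psi=\sup_j\psi_j$ belongs to $W^{1,1}(\B_1)$ and that $\mathcal F(\psi)\le\sum_j\mathcal F(\psi_j)<\infty$.

Since $F$ is convex and superlinear, $\mathcal F$ attains its minimum in $\psi+W^{1,1}_0(\B_1)$ at some function $u$. In particular, $u$ is a local minimizer.

\step{3}{The minimizer is unbounded} Fix $j$, and set $u_j=\min\{u,\psi_j\}$. Since $\psi_j\le\psi$, we have $u_j\in\psi_j+W^{1,1}_0(\B_1)$ and $\max\{u,\psi_j\}\in\psi+W_0^{1,1}(\B_1)$. The identity
$$\mathcal F(u_j)+\mathcal F(\max\{u,\psi_j\})=\mathcal F(u)+\mathcal F(\psi_j),$$
the minimality of $u$ and \eqref{upper} imply that
\begin{equation}\label{upper2}
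\mathcal F(u_j)\le2\lambda_j\sigma_j .
\end{equation}
Suppose that $u\le4^{n-1}b_j$ a.e. in $\B_{1/2}$. For $z\in\frac14\Sigma_j$, consider the chord $I_z=(z+\R e_j)\cap\B_1$. It has length at most $2$, it crosses $\B_{1/2}$, and $\psi_j\ge3\cdot4^{n-1}b_j$ on it. For a.e. such $z$, the function $u_j$ is absolutely continuous on $I_z$ and equals $\psi_j$ at both endpoints. Therefore
$$\int_{I_z}|\nabla u_j\cdot e_j|\,d\mathcal H^1\ge4^nb_j,\qquad\text{whence}\qquad\int_{I_z}F(\nabla u_j)\,d\mathcal H^1\ge(4^n-2)\lambda_j .$$
Integration over $\frac14\Sigma_j$ yields
$$\mathcal F(u_j)\ge4^{1-n}(4^n-2)\lambda_j\sigma_j>2\lambda_j\sigma_j,$$
which contradicts \eqref{upper2}. Hence $\operatorname{ess\,sup}_{\B_{1/2}}u>4^{n-1}b_j$ for every $j$. Since $b_j\to\infty$, the minimizer $u$ is not locally bounded. \qed

\end{document}
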